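# Factorization of Birational Morphisms of Threefolds into Weighted Blow-downs and Flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a projective birational morphism of log smooth threefolds which is an isomorphism off the boundary is a composite of weighted blow-downs and weighted flips, in every characteristic. We also find equations for all threefold dlt flips on which two components of the reduced boundary have opposite signs.

## 0. Introduction

By Zariski's theorem, a birational morphism of smooth projective surfaces is a sequence of blow-downs. In dimension 3 smooth blow-downs do not suffice, and it is an old problem to find explicit operations that replace them (cf. [Pi]).

The known answers are in characteristic 0. Mori theory decomposes a morphism into terminal divisorial contractions and flips, but these can be very complicated ([KM], [Mo], [HTU]). They are reduced to simpler maps in [CH] and [Ch], at the cost of flops and further blow-ups. Weak factorization [AKMW] and toroidalization [Cu] also blow up the source. In positive characteristic the relative log minimal model program exists [HW], but its steps have not been described, and log terminal threefolds can have non-normal boundary components or fail to be Cohen–Macaulay ([CT1], [To]).

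We solve the problem for morphisms of log smooth pairs, over an algebraically closed field of any characteristic. Such a morphism is a composite of weighted blow-downs and weighted flips. Each step is locally a variation of the quotient of $\mathbb A^4$ by a diagonalizable group of dimension 1, and no divisor is ever extracted. In fact, every run of the log minimal model program over a log smooth threefold consists of such steps.

Following [Re], [Th] and [Co], we encode a step in a variety $V$ with a torus action (§1). As in [HW], we use two boundary components $S$ and $T$ that have opposite signs on the extremal ray. They become principal divisors on $V$, and their intersection has a torus action of complexity one. We show that the normalization of this intersection is toric (§3). A form of $F$-adjunction (§2; cf. [Sc], [Da]) then shows that the intersection itself is normal.

This leads to the Classification Theorem (Theorem 4.1): the step is a quotient of a hypersurface
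$$xy=f(z,s,t),\qquad f(z,0,0)=z^n.$$
For flips this needs no hypothesis on the singularities beyond $\mathbb Q$-factorial dlt. It covers every flip that meets the double locus of a dlt degeneration of surfaces (Corollary 4.4). The technique of passing to a cover and recovering its equation from a Cartier section is used in [Ka] for the singularities of semistable threefolds. Terminal flips that are assumed to be quotients of hypersurfaces are studied in [Br].

In §5 we bound the length of the program (Theorem 5.3). We then work backwards from its end and find that $n=1$ at every step. This proves the main result, the Factorization Theorem (Theorem 5.5).

We do not treat morphisms without normal crossing boundaries, although these can always be arranged by blowing up the source and the target [CP]. Nor do we classify flips on which no reduced boundary component is positive.

## 1. Cox space

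Varieties are quasi-projective over an algebraically closed field $k$, and boundaries have rational coefficients. The terminology is that of [Ko].

**1.1. Assumption.** Let $(Y,\Delta)$ be a $\mathbb Q$-factorial dlt threefold. Let $\varphi:Y\to Z$ be a projective birational morphism to a normal variety, not an isomorphism. We call $\varphi$ a *step* if the following hold.

1. The contracted curves span a single ray $R$, and $(K_Y+\Delta)\cdot R<0$.
2. Every Weil divisor $L$ with $L\cdot R=0$ has a multiple that is the pull-back of a Cartier divisor on $Z$.
3. A component $S$ of $\lfloor\Delta\rfloor$ satisfies $S\cdot R<0$. Either $\varphi$ contracts $S$, and we put $Y^+=Z$, or $\varphi$ is small and has a flip $Y^+\to Z$.

In §§1, 3 and 4 we assume that $\varphi$ is a step.

**1.2. Theorem** ([BCHM] in characteristic 0; [HW, Theorem 1.1] in characteristic $p$). *Let $(Y,\Delta)$ be a $\mathbb Q$-factorial dlt threefold, projective and birational over a normal $\mathbb Q$-factorial variety $X$, with exceptional locus in $\lfloor\Delta\rfloor$. If $K_Y+\Delta$ is not nef over $X$, it has a negative extremal ray over $X$. Every such ray gives a step, whose output satisfies the same hypotheses. Some sequence of steps ends with $K+\Delta$ nef over $X$.*

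In characteristic $p$, condition (2) can be checked as follows. The divisor $L$ is semiample over $Z$ on the normalization of $S$, by the base point free theorem for surfaces [Ta]. This normalization is a universal homeomorphism [HW, Theorem 1.2]. Finally, relative semiampleness can be tested on fibers [CT2].

Fix a closed point $Q\in\varphi(\operatorname{Exc}\varphi)$. We replace $Z$ by an affine neighborhood of $Q$ and shrink it when necessary. Choose a rational 3-form $\theta$ and put $K_Y=\operatorname{div}\theta$. Let $D_1,\dots,D_r$ be distinct prime divisors that include the components of $\Delta$ and of $K_Y$. We also allow some $D_j$ to be empty.

We regard elements $L$ of $M=\mathbb Z^r$ as divisors. Fixing a generator of $R$, we put $\operatorname{wt}L=L\cdot R$. Define
$$A=\bigoplus_{L\in M}H^0(Y,\mathcal O_Y(L))\,\chi^L,\qquad V=\operatorname{Spec}A,\qquad \tilde Y=\operatorname{Spec}_Y\bigoplus_{L\in M}\mathcal O_Y(L).$$
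The torus $G=\operatorname{Spec}k[M]$ acts on $V$ and $\tilde Y$, which have dimension $r+3$. We define $\tilde Y^+$ in the same way, and write $s=\chi^S\in A$.

Since $Y$ is $\mathbb Q$-factorial, the fibers of $\tilde Y\to Y$ are orbits with finite stabilizers. Over the smooth locus of $Y$ this map is a $G$-torsor.

**1.3. Lemma.**

1. *$A$ is normal and finitely generated, and $V/\!\!/G=Z$.*
2. *$\tilde Y$ is the open subset of $V$ where some homogeneous function of positive weight is nonzero.*
3. *The open set $\{s\ne0\}\subset V$ is an open subset of $\tilde Y^+$.*
4. *The canonical sheaf of $V$ is generated by $\Omega=\chi^{-K_Y}\,\theta\wedge d\log\chi^{D_1}\wedge\dots\wedge d\log\chi^{D_r}$.*

*Proof.* (1) The ring $A$ is cut out of $k(Y)[M]$ by valuations, so it is normal. By (1.1)(2), it has homogeneous units in all degrees of a subgroup of finite index in $\ker(\operatorname{wt})$.

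The algebra $\bigoplus_{m\in\mathbb Z}H^0(Y,mS)$ is finitely generated. For $m\le0$ this holds because $-S$ is $\varphi$-ample. For $m\ge0$ it holds because $S$ is exceptional or the flip exists. So a Veronese subalgebra of $A$ of finite index is finitely generated, and hence so is $A$.

(2) A homogeneous $h$ of positive weight is a section of an ample $\mathbb Q$-Cartier divisor. The open sets $Y_h$ are affine and cover $Y$, and $A_h=\bigoplus H^0(Y_h,L)$.

(3) We have $A_s=\bigoplus H^0(Y\setminus S,L)$. The variety $Y\setminus S$ agrees in codimension 1 with the affine open set $Y^+\setminus S^+$. Here $S^+$ is the transform of $S$, and is empty in the divisorial case.

(4) The complement of $\tilde Y$ in $V$ has codimension at least 2, since both have ring of functions $A$. So we may work on the torsor over the smooth locus of $Y$. There the divisor of $\theta\wedge\bigwedge_j d\log\chi^{D_j}$ is the pull-back of $K_Y$, which is $\operatorname{div}\chi^{K_Y}$. Q.E.D.

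Let $O$ be the unique closed orbit of $V$ over $Q$. Every closed invariant set that meets the fiber over $Q$ contains $O$. In particular, a homogeneous function that does not vanish on $O$ becomes a unit after shrinking $Z$, and so has weight 0. Hence $O=\operatorname{Spec}k[M_0]$ with $M_0$ of finite index in $\ker(\operatorname{wt})$. Thus $O$ has codimension 4.

**1.4. Definition.** Choose homogeneous units $\varepsilon_1,\dots,\varepsilon_{r-1}$ whose degrees form a basis of $M_0$. Let $o\in O$ be the point where they all equal 1. The *slice* $B$ of $\varphi$ at $Q$ is the completion at $o$ of
$$A'=A/(\varepsilon_1-1,\dots,\varepsilon_{r-1}-1).$$

The ring $A'$ is graded by the rank one group $\Lambda=M/M_0$, and its piece of degree $[L]$ is $H^0(Y,L)$. The closure $B_\lambda$ of $A'_\lambda$ in $B$ consists of the *semi-invariants* of degree $\lambda$.

The module $B_\lambda$ is the $\mathfrak m_Q$-adic completion of $A'_\lambda$. Indeed, modulo $\mathfrak m_Q^i$ the graded pieces of $A'$ are finite-dimensional, and the powers of the ideal of $o$ have zero intersection by Krull's theorem. Therefore $B_0=\hat{\mathcal O}_{Z,Q}$, and
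$$\operatorname{Proj}\bigoplus_{m\ge0}B_{m\lambda}$$
is the base change to $B_0$ of $Y$ if $\operatorname{wt}\lambda>0$, and of $Y^+$ if $\operatorname{wt}\lambda<0$. So the slice determines the step over $\hat{\mathcal O}_{Z,Q}$.

The same construction applies to the identity morphism at a point of a $\mathbb Q$-factorial threefold. In that case $\Lambda$ is finite and $\dim B=3$.

## 2. Normality criterion

**2.1. Lemma.** *Let $V=\operatorname{Spec}A$ be a normal variety whose canonical sheaf is generated by $\Omega$. Let $C\subset V$ be a subvariety of codimension 2, and suppose that $s,t\in A$ generate the maximal ideal of $\mathcal O_{V,C}$. Let $\Omega_C$ be the residue of $\Omega/st$, regarded as a rational form on the normalization $\bar C$ of $C$.*

1. *$\Omega_C$ vanishes along no divisor of $\bar C$.*
2. *Suppose that $\Omega_C$ has no poles, and that $\bar C$ is locally étale over toric varieties. Then $C$ is normal, and near $C$ its ideal is generated by the regular sequence $s,t$.*

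*Proof.* In characteristic 0, spread the data out over a finitely generated $\mathbb Z$-algebra. The hypotheses hold on general closed fibers, and the conclusions pass from these fibers to the generic one. So we may assume that $\operatorname{char}k=p>0$.

Let $\operatorname{Tr}$ be the Cartier operator on rational forms of top degree. Define $\psi:A\to A$ by
$$\psi(a)\,\Omega=\operatorname{Tr}\big((st)^{p-1}a\,\Omega\big).$$
Then $\psi(b^pa)=b\psi(a)$, and $\psi$ preserves $I=(s,t)$. It therefore preserves the ideal $\mathfrak p=I\mathcal O_{V,C}\cap A$ of $C$. Since $\operatorname{Tr}$ commutes with residues, the induced map $\psi_C$ on $A/\mathfrak p$ satisfies
$$\psi_C(a)\,\Omega_C=\operatorname{Tr}(a\,\Omega_C).$$
This formula extends $\psi_C$ to $k(C)$.

Let $\bar A$ be the normalization of $A/\mathfrak p$, and let $\mathfrak c$ be the conductor. For $a\in\mathfrak c$ and $b\in\bar A$ we have $b\psi_C(a)=\psi_C(b^pa)\in A/\mathfrak p$. So $\mathfrak c$ is stable under $\psi_C$.

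Suppose that $\mathfrak c\,\Omega_C$ has order $m$ along a divisor. Its image under $\operatorname{Tr}$ has order $\lfloor m/p\rfloor$. Stability gives $\lfloor m/p\rfloor\ge m$, hence $m\le0$. This proves (1).

In case (2), $\Omega_C$ generates the canonical sheaf of $\bar C$. So $\psi_C^e$ generates $\operatorname{Hom}(F^e_*\bar A,\bar A)$ for every $e$. Toric rings are strongly $F$-regular, so $\bar A$ is the only nonzero stable ideal of $\bar A$. Thus $\mathfrak c=\bar A$, and $C$ is normal.

The ideal $(I:\mathfrak p)$ is also stable, because $b\psi(a)=\psi(b^pa)\in I$ for $a\in(I:\mathfrak p)$ and $b\in\mathfrak p$. Its image in $A/\mathfrak p$ is nonzero, so it is the unit ideal. Hence $I=\mathfrak p$ near $C$. The sequence $s,t$ is regular there because $V$ satisfies $(S_2)$. Q.E.D.

## 3. Double locus

**3.1. Assumption.** In this section we assume the following in addition to (1.1).

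1. A component $T$ of $\lfloor\Delta\rfloor$ satisfies $T\cdot R>0$.
2. If $\varphi(S)$ is a point, then the normalization of $\varphi(T)$, with the different of $(Z,\varphi_*\Delta)$, is formally a toric pair at each point over $Q$.

Condition (2) is empty for flips and for contractions to a curve.

The fiber $\varphi^{-1}(Q)$ lies in $S$ and meets $T$. Choose a component $\Gamma$ of $S\cap T$ that meets this fiber, and let $\bar\Gamma$ be its normalization.

We use the following facts about adjunction for dlt pairs. They are checked on a log resolution, and so hold in every characteristic ([Ko, Chapter 4], [CP]).

- At the generic point of $\Gamma$, the pair is log smooth with boundary $S+T$.
- The normalizations $\bar S$ and $\bar T$, with their differents, are dlt surfaces.
- We have $(K_Y+\Delta)|_{\bar\Gamma}=K_{\bar\Gamma}+\sum\delta_PP$ with $0\le\delta_P\le1$. This different can be computed through either surface.
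- If $\delta_P=1$, then $P$ is a *triple point*: the pair is log smooth there, with three reduced boundary components.

Let $\Gamma_S\subset\bar S$ and $\Gamma_T\subset\bar T$ be the curves over $\Gamma$. Each is a connected component of the preimage of $S\cap T$. Indeed, a point on a second component would have $\delta_P=1$, whereas $S\cap T$ is smooth at a triple point.

**3.2. Lemma.** *If $\varphi$ contracts $\Gamma$, then $\bar\Gamma\cong\mathbb P^1$, $\sum\delta_P<2$, and $\delta_P\neq0$ for at most two points $P$.*

*Proof.* The first two assertions follow from $(K_Y+\Delta)\cdot\Gamma<0$. Since $\Gamma_S^2=T\cdot\Gamma>0$, the surface $S$ is contracted to a point. Hence $\Gamma_T$ is the whole fiber of $\bar T$ over a point of the normalization of $\varphi(T)$. We work over this point.

Let $W_0$ be its minimal resolution, and let $W$ be the minimal resolution of $\bar T$. There is a morphism $W\to W_0$. Consider the union of the exceptional curves and the transform of the different. By (3.1)(2), it is a normal crossing chain on $W_0$. So it has normal crossings on every smooth surface dominating $W_0$.

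If $\delta_P\ne0$, then $P$ is a singular point of $\bar T$ or lies on another component of the different. Suppose that there are three such points. Then the transform of $\Gamma_T$ on $W$ meets the other curves in three points, so $W\ne W_0$.

This transform is the only exceptional curve on $W$ that can be a $(-1)$-curve. So $W\to W_0$ factors through its contraction. The contraction produces three branches through one point, which contradicts normal crossings. Q.E.D.

Put $t=\chi^T$. Let $C\subset V$ be the closure of the part of $\tilde Y$ over the generic point of $\Gamma$. It is invariant, and it has dimension $r+1$. Its image in $Z$ is closed, so it contains $Q$. Hence $O\subset C$.

**3.3. Theorem.** *Near $O$, the variety $C$ is normal and is defined by the regular sequence $s,t$, and $\Omega_C$ generates its canonical sheaf. The ideal of $O$ in $C$ is generated there by homogeneous functions $x,y,z$ with*
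$$xy=z^n$$
*for some $n\ge1$.*

*At most one further component $U$ of $\lfloor\Delta\rfloor$ meets $\varphi^{-1}(Q)$. If there is one, then $n=1$ and we can take $y=\chi^U$.*

*Proof.* *Step 1. Invariant divisors.* Trivialize the torsor at the generic point of $\Gamma$. This gives homogeneous rational functions $u^L$ on $C$, multiplicative in $L\in M$. Every homogeneous rational function on $C$ is $au^L$ with $a\in k(\Gamma)$.

Let $\Sigma$ be an invariant prime divisor of $\bar C$, with valuation $v$. Then
$$v(au^L)=e\operatorname{ord}_P(a)+\mu(L),$$
where $e\geq 0$ and $\mu$ is linear. On a sum of terms of distinct degrees, $v$ takes the minimum. If $e>0$, then $P$ is a point of $\bar\Gamma$, because $\varphi$ is proper. If $e=0$, we call $\Sigma$ *horizontal*, and take $P$ to be the generic point, with $\delta_P=0$.

Take $N$ sufficiently divisible. Choose $h=h_0\chi^{-N(K_Y+\Delta)}\in A$ such that $h_0$ generates $\mathcal O_Y(-N(K_Y+\Delta))$ at the image of $P$. Put $b=\chi^{N(\Delta-S-T)}\in A$, and write $d\log u=\bigwedge_j d\log u^{D_j}$. Then
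$$(\Omega/st)^N=b\,h\,(\theta^N/h_0)\wedge(d\log u)^N.$$

The form $\theta^N/h_0$ is a local generator of the $N$-th log canonical sheaf. So its residue on $\bar\Gamma$ has order $-N\delta_P$ at $P$. Let $\xi$ be a local coordinate at $P$. The valuation $v$ is monomial in $\xi$ and $u$, so $d\log\xi\wedge d\log u$ has a simple pole along $\Sigma$. Taking residues, we obtain
$$v(\Omega_C)+1=\frac{v(b)+v(h)}{N}+e(1-\delta_P).\tag{$*$}$$
All terms on the right are nonnegative.

If $v(h)=0$, then the image of $\Sigma$ meets $\tilde Y$. In that case $e>0$, because $C$ is a torsor over the generic point of $\Gamma$. If moreover $\delta_P=1$, then a third boundary component passes through $P$, and $v(b)>0$.

So the right side of $(*)$ is always positive. As $\Omega_C$ is semi-invariant, it has no poles. By Lemma 2.1(1) it has no zeros either. Hence both sides of $(*)$ equal 1.

*Step 2. Toric structure.* A homogeneous rational function is regular on $\bar C$ if and only if it has no pole along an invariant divisor.

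Suppose first that $\Gamma$ is not contracted. Then $\bar\Gamma$ is affine and equals $\bar C/\!\!/G$. Over a neighborhood of $P\in\bar\Gamma$, only the finitely many divisors that are horizontal or lie over $P$ matter. They impose linear inequalities on the exponents of the monomials $\xi^au^L$. So over this neighborhood, $\bar C$ is the base change of an affine toric variety by the étale map $\xi$ to $\mathbb A^1$.

Suppose next that $\Gamma$ is contracted. Homogeneous functions of negative weight vanish on $C$, because $\Gamma$ is complete. Those of positive weight vanish off $\tilde Y$. Since $C$ lies over $Q$, it follows that $\dim(C\setminus\tilde Y)\le r-1$. So the invariant divisors of $\bar C$ are the closures of the orbits over the points $P\in\bar\Gamma$, one for each $P$. Denote their invariants by $e_P$ and $\mu_P$.

By Lemma 3.2 we can choose a coordinate $\xi$ on $\bar\Gamma=\mathbb P^1$ such that $\delta_P=0$ for $P\ne0,\infty$. For these $P$, formula $(*)$ gives $e_P=1$. Multiply $u^L$ by
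$$\prod_{P\ne0,\infty}(\xi-\xi(P))^{-\mu_P(L)}.$$
This makes $\mu_P=0$ for $P\neq0,\infty$. The ring of $\bar C$ is then spanned by monomials $\xi^au^L$, so $\bar C$ is toric.

In both cases Lemma 2.1(2) applies, and it gives the first assertion. In the first case it also shows that $\bar\Gamma=C/\!\!/G$ embeds in $Z$. So only one point of $\bar\Gamma$ lies over $Q$.

*Step 3. The equation.* The character lattice of the toric variety has rank $r+1$. The units $\varepsilon_i$ give $r-1$ independent invertible monomials. So its cone has dimension at most 2.

If $C$ is smooth along $O$, choose homogeneous generators $x,y$ of the ideal of $O$, and put $z=xy$. Otherwise the cone is a singular Gorenstein cone of dimension 2. The toric variety is then
$$\{xy=z^n\}\times\mathbb G_m^{r-1},\qquad n\ge2,$$
where $x,y,z$ are monomials. Its singular locus is irreducible of dimension $r-1$ and contains $O$, so it equals $O$.

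*Step 4. A third component.* If $U$ meets $\varphi^{-1}(Q)$, then $\chi^U$ vanishes on $O$. Let $\Sigma\supset O$ be a component of its divisor on $C$. Since $v(b)\ge Nv(\chi^U)$, formula $(*)$ forces
$$v(\chi^U)=1,\qquad v(h)=0,\qquad \delta_P=1.$$
So $\Sigma$ is the closure of the fiber of $\tilde Y$ over a triple point $P\in\Gamma\cap U$, and $\varphi(P)=Q$.

There is at most one triple point of $\Gamma$ over $Q$, by Step 2 or because $\sum\delta_P<2$. Hence $U$ and $\Sigma$ are unique. The divisor $\Sigma$ is toric, and it is smooth because the cone has dimension at most 2. It is defined by $\chi^U$ near $O$. Therefore $C$ is smooth along $O$, and $\chi^U$ can serve as $y$. Q.E.D.

## 4. Classification of contractions

**4.1. Classification Theorem.** *Under (1.1) and (3.1), the slice of $\varphi$ at $Q$ is*
$$B=k[[x,y,z,s,t]]/(xy-f(z,s,t)),\qquad f(z,0,0)=z^n,\quad n\ge1.$$
*The coordinates and the equation are semi-invariant. The divisors $S$ and $T$ are given by $s$ and $t$, and*
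$$\deg z=[-(K_Y+S+T)]\in\Lambda.$$
*If a third component of $\lfloor\Delta\rfloor$ meets $\varphi^{-1}(Q)$, then $B=k[[x,y,s,t]]$ and this component is given by $y$.*

*Proof.* Lift the functions $x,y,z$ of Theorem 3.3 to homogeneous elements of $A$. The $\varepsilon_i-1$ are coordinates on $O$ at $o$. So there is a surjection
$$k[[x,y,z,\varepsilon_1-1,\dots,\varepsilon_{r-1}-1]]/(xy-z^n)\longrightarrow\hat{\mathcal O}_{C,o}.$$
The source is a domain of the same dimension as the target, so this is an isomorphism.

Hence $s,t,\varepsilon_1-1,\dots,\varepsilon_{r-1}-1$ is a regular sequence at $o$. After permuting it, we see that $s,t$ is a regular sequence in $B$, with quotient $k[[x,y,z]]/(xy-z^n)$. If $n=1$, this gives $B=k[[x,y,s,t]]$, and we take $z=xy$.

In general it gives $B=k[[x,y,z,s,t]]/(F)$, with $F\equiv xy-z^n$ modulo $(s,t)$. Replacing $F$ by its part of degree $\deg xy$, we may assume that it is semi-invariant. Write
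$$F=xy-z^n+xg_1+yg_2+g_3(z,s,t),$$
with the $g_i\in(s,t)$ semi-invariant. The substitution $x\mapsto x-g_2$, $y\mapsto y-g_1$ moves the unwanted terms involving $x$ or $y$ into a higher power of $(s,t)$. Repeating it gives the normal form.

Finally, both $\Omega_C$ and $d\log x\wedge dz\wedge\bigwedge_i d\log\varepsilon_i$ generate the canonical sheaf of $C$ at $o$. Their degrees are $-(K_Y+S+T)$ and $\deg z$, so these agree modulo $M_0$. Q.E.D.

Every $n$ occurs. For example, take $xy=z^n+t$ with $\mathbb G_m$-weights $(n+1,-1,1,-1,n)$ on $(x,y,z,s,t)$.

**4.2. Corollary.** *Suppose in addition that $\Delta$ is reduced. We can label the coordinates so that*
$$\operatorname{wt}x>0,\qquad\operatorname{wt}t>0,\qquad\operatorname{wt}s<0,$$
*and $\operatorname{wt}z>0$ if $n\ge2$. There are two cases.*

1. *If $\operatorname{wt}y<0$, then $\varphi$ is small. Its fiber over $Q$ is $\{y=s=0\}$, and no component of this fiber lies in $T$. The fiber of $Y^+$ is the irreducible curve $\{x=z=t=0\}$. It lies in $T^+$ and in no other boundary component.*
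2. *If $\operatorname{wt}y\ge0$, then $Z$ is formally a quotient of $\{xy=f(z,1,t)\}$ by a finite diagonalizable group scheme, and $\varphi$ is its weighted blow-up. The center is a curve if $\operatorname{wt}y=0$, and a point otherwise.*

*Proof.* The class $-(K_Y+\Delta)$ has positive weight. It equals $\deg x$ if there is a third component. Otherwise it equals $\deg z$, and then $\operatorname{wt}x+\operatorname{wt}y=n\operatorname{wt}z>0$. This gives the signs. If $n=1$, we eliminate $z$.

In case (1) no variable has weight 0. So the locus over $Q$ is the union of the zero set of the negative variables and the zero set of the positive ones. These give the fibers of $Y$ and $Y^+$, respectively.

In case (2) the only negative variable is $s$, so $Y^+=Z$ is the chart $s=1$. The ideal $\varphi_*\mathcal O_Y(-mS)$ is generated by the invariant monomials in $x,y,z,t$ of weight at least $m|\operatorname{wt}s|$. Q.E.D.

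**4.3. Corollary.** *Suppose that $\Delta$ is reduced, and that the divisor $\{t=0\}$ on $\tilde Y^+$ is smooth. Then $n=1$.*

*Proof.* Suppose that $n\ge2$. Each monomial $z^as^b$ of $f(z,s,0)$ has weight $n\operatorname{wt}z$. Since $\operatorname{wt}z>0>\operatorname{wt}s$, we have $a\ge n$.

Lift the coordinates to homogeneous elements of $A\otimes\hat{\mathcal O}_{Z,Q}$. The relation $xy=f$ lifts as well, after each monomial of $f$ is multiplied by a Laurent monomial in the $\varepsilon_i$. Comparing dimensions, we get
$$\hat{\mathcal O}_{V,o}/(t)=k[[x,y,z,s,\varepsilon_1-1,\dots,\varepsilon_{r-1}-1]]/(xy-z^ng)$$
with $g$ a unit. This ring is singular along $x=y=z=0$, and $s$ does not vanish identically there. This contradicts the hypothesis, by Lemma 1.3(3). Q.E.D.

**4.4. Corollary.** *Let $(Y,\Delta)$ be a $\mathbb Q$-factorial dlt threefold, projective and flat over a smooth curve. Let $Y_0$ be a fiber whose support lies in $\lfloor\Delta\rfloor$. Consider an extremal $(K_Y+\Delta)$-flipping contraction over the curve. If a flipping curve meets two components of $Y_0$, then the flip is described by Theorem 4.1.*

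*Proof.* Suppose that every component of $Y_0$ is trivial on the ray. Then the flipping curve lies in both of the components that it meets. It has self-intersection 0 on their normalizations, as in the proof of Lemma 3.2. So it cannot be contracted by a small morphism.

Hence some component is nontrivial on the ray. Since $Y_0$ is numerically trivial, two components have opposite signs. The flip exists by [BCHM] or [HW, Proposition 3.4], and (1.1)(2) holds as explained after Theorem 1.2. Q.E.D.

## 5. Factorization theorem

**5.1. Definition.** A step is *elementary* if its slice at every point of $\varphi(\operatorname{Exc}\varphi)$ is a power series ring in four semi-invariant variables. At least two of the weights are then positive, and at least one is negative.

The map $Y\dashrightarrow Y^+$ is a *weighted blow-down* if exactly one weight is negative. It is a *weighted flip* if two weights are negative.

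**5.2. Assumption.** Let $\pi:Y\to X$ be a projective birational morphism of smooth threefolds. Let $D_X$ be a reduced simple normal crossing divisor on $X$. We assume that $\pi$ is an isomorphism over $X\setminus D_X$, and that
$$D=\pi^{-1}(D_X)_{\rm red}=D_1+\dots+D_r$$
has simple normal crossings.

We use the same letters for the transforms of these divisors on later models. Write
$$\pi^*D_X=\sum d_jD_j,\qquad K_Y+D=\pi^*(K_X+D_X)+\sum a_jD_j.$$
Here $d_j>0$, and $\sum a_jD_j$ is effective and exceptional. Locally over $X$ we take $\theta$ to be a generator of $\omega_X$. The same lattice $M=\bigoplus\mathbb ZD_j$ then serves for every model.

Every step of a $(K_Y+D)$-minimal model program over $X$ satisfies (3.1)(1). Indeed, $S\cdot R<0$ and $\sum d_jD_j\cdot R=0$.

**5.3. Theorem.** *Under (5.2), every $(K_Y+D)$-minimal model program over $X$ has at most $r\sum_j\rho(D_j/X)$ steps.*

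*Proof.* Let $h_j$ be the number of indices $i$ with $a_i/d_i\le a_j/d_j$. On each model put
$$\Phi=\sum_j h_j\,\rho(\bar D_j/X),$$
where $\bar D_j$ runs over the normalizations of the surviving components. These surfaces are dlt, hence $\mathbb Q$-factorial. We show that every step decreases $\Phi$.

A divisorial contraction removes a positive term and increases none of the others.

For a flip we use Corollary 4.2(1). Let $\ell$ be the number of points of $\varphi(\operatorname{Exc}\varphi)$. The only component that is positive on $R$ is $T$, and its Picard number rises by $\ell$. The Picard number of each negative component drops by at least $\ell$. No other component meets the exceptional locus.

We have $\sum d_jD_j\cdot R=0$ and $\sum a_jD_j\cdot R<0$. So some negative component has a larger ratio $a_j/d_j$ than $T$ has. Hence $\Phi$ decreases. Q.E.D.

**5.4. Lemma.** *Let $\pi':Y'\to X$ be a projective birational morphism from a normal variety. Suppose that all its exceptional divisors have log discrepancy 0 for $(X,D_X)$. Then $\pi'$ is toroidal: locally on $X$, it is the base change of a toric morphism by the smooth map $X\to\mathbb A^c$ given by the equations of the components of $D_X$.*

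*Proof.* Since $X$ is smooth, there is an effective exceptional divisor $E$ such that $-E$ is ample over $X$. Thus
$$Y'=\operatorname{Proj}_X\bigoplus_{m\geq0}\pi'_*\mathcal O_{Y'}(-mE).$$
A divisorial valuation of log discrepancy 0 is monomial in the equations of $D_X$. So each $\pi'_*\mathcal O_{Y'}(-mE)$ is a monomial ideal in these equations. Q.E.D.

**5.5. Factorization Theorem.** *Under (5.2), the morphism $\pi$ is a composite*
$$Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_m\dashrightarrow\cdots\dashrightarrow Y_l=X$$
*of weighted blow-downs and weighted flips over $X$, with the following properties.*

1. *Each $Y_i$ is $\mathbb Q$-factorial and projective over $X$, and each step is an isomorphism over $X\setminus D_X$.*
2. *Each pair $(Y_i,D)$ is formally, at every closed point, the quotient of $\mathbb A^3$ with some of its coordinate planes by a finite diagonalizable group scheme.*
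3. *The first $m$ steps can be any complete $(K_Y+D)$-minimal model program over $X$, and $m\le r\sum_j\rho(D_j/X)$.*
4. *The pair $(Y_m,D)$ is log smooth, and the remaining steps are toroidal.*

*Proof.* Run any $(K_Y+D)$-minimal model program over $X$. By Theorem 5.3 it ends with a model $Y_m$ within the stated bound. On $Y_m$ the divisor $\sum a_jD_j$ is effective, exceptional and nef over $X$. So it is zero, by the negativity lemma.

By Lemma 5.4, $Y_m\to X$ is toroidal. The pair $(Y_m,D)$ is dlt, so it is log smooth at the generic point of every stratum. Hence all the cones are regular, and $(Y_m,D)$ is log smooth.

Say that a variety with functions $\chi^{D_j}$ is *log smooth* if it is smooth and, at each point, those $\chi^{D_j}$ that vanish form part of a regular system of parameters. If $\tilde Y_i$ is log smooth, then its slice at any closed point of $Y_i$ is a power series ring in three semi-invariants, and these include the equations of the boundary. This gives property (2) for $Y_i$.

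We prove that $\tilde Y_i$ is log smooth by descending induction on $i\le m$. For $i=m$ it is a torsor over a log smooth pair.

Assume the claim for $i+1$, and let $\varphi:Y_i\to Z$ be the step that leads to $Y_{i+1}$. If $\varphi$ contracts a divisor to a point, then $Z=Y_{i+1}$ is formally a toric pair there. So (3.1)(2) holds in every case, and Theorem 4.1 applies at each point $Q\in\varphi(\operatorname{Exc}\varphi)$.

Corollary 4.3 now gives $n=1$, so the step is elementary. By Theorem 3.3, $V$ is log smooth along $O$. This condition is open and invariant, so it holds over a neighborhood of $Q$. Hence $\tilde Y_i\subset V$ is log smooth over $\operatorname{Exc}\varphi$. Elsewhere $\tilde Y_i$ agrees with $\tilde Y_{i+1}$. This completes the induction.

It remains to factor $Y_m\to X$. Lower the coefficients of the non-exceptional components of $D$ to $\frac12$, and take a terminating program from Theorem 1.2. Every exceptional divisor has positive log discrepancy for $(X,\frac12D_X)$, so all of them are contracted. Since $X$ is smooth, the program ends with $X$.

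By Lemma 5.4, each contraction in this program is locally the smooth base change of a toric morphism. The components of $D$ correspond to the toric divisors. The algebra of sections of all invariant divisors on a toric variety is a polynomial ring in their equations, over a Laurent polynomial ring [Co]. So the corresponding variety $V$ is log smooth. Therefore these steps are elementary too, and their models satisfy (2).

All exceptional loci lie in $D$, which gives (1). Q.E.D.
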